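\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rU}{\mathrm{U}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Ver}{\mathrm{Ver}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\diag}{diag}

\title{\bf Frobenius--Perron dimensions in symmetric tensor categories
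of moderate growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cC$ be a symmetric tensor category of moderate growth over an
algebraically closed field of characteristic $p>0$, and let $d(X)$ be
the exponential growth rate of the length of $X^{\otimes n}$. We prove
that $d$ is a homomorphism of the Grothendieck ring, that tensor
functors preserve it, and that each of its values lies in one of the
rings $\bbZ[2\cos(\pi/p^r)]$. For example, every value strictly between
$1$ and $2$ has the form $2\cos(\pi/p^r)$. These statements are
predicted by the conjecture of Benson, Etingof and Ostrik; we assume
neither finiteness nor Frobenius exactness. The proof attaches to $X$ a
point in the maximal ideal space of an invariant function algebra on a
unitary group and shows that this point is a group element of finite
order. As an application, the simple objects of a finitely generated
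category are described in terms of one object and a Frobenius exact
subcategory.
\end{abstract}

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, let
$\cC$ be a symmetric tensor category over $k$, and let $\ell(X)$ denote
the length of an object $X$. The category has {\it moderate growth} if
\begin{equation}\label{defd}
d(X)=\lim_{n\to\infty}\ell(X^{\otimes n})^{1/n}
\end{equation}
is finite for every $X$. For representations of an algebraic group,
$d(X)=\dim X$. In general there is no underlying vector space, and
$d(X)$ need not be an integer. For instance, the Verlinde category
$\Ver_5$ contains a simple object with $X\otimes X\cong\one\oplus X$,
for which $d(X)=2\cos(\pi/5)$. We answer two questions about $d$. Is it
always a dimension, that is, additive and multiplicative? Which ring do
its values generate? The first answer is yes (Theorem~\ref{dimen}). The
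ring generated by the values in all categories over $k$ is the union of
the rings $\bbZ[2\cos(\pi/p^r)]$ (Corollary~\ref{cyclo} and
Example~\ref{verli}).

The second answer comes from a more precise statement. The exterior
powers $\La^iX$ vanish for large $i$; let $\La^mX$ be the last nonzero
one. There is a unitary $m\times m$ matrix $g_X$ such that $d(\La^iX)$
is the trace of $\La^ig_X$ for each $i$, and
\[
g_X^{\,2p^r}=1\quad\text{for some }r.
\]
This is the main result of the paper (Theorem~\ref{main}).

In characteristic zero both questions are settled by Deligne's theorem
\cite{De}: a category of moderate growth has a tensor functor to super
vector spaces, so $d$ is an integer valued dimension. In characteristic
$p$, Ostrik \cite{Os} constructed a tensor functor to $\Ver_p$ for each
symmetric fusion category. Coulembier, Etingof and Ostrik \cite{CEO1}
proved that a category of moderate growth has such a functor exactly
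when it is Frobenius exact. They studied (\ref{defd}) under the name
{\it growth dimension}, and their theorem shows that in the Frobenius
exact case it is a dimension with values in $\bbZ[2\cos(\pi/p)]$. Their
paper is the closest to the present one. For finite tensor categories,
$d$ is the classical Frobenius--Perron dimension \cite{EGNO}. The
categories $\Ver_{p^r}$ of \cite{BE}, \cite{BEO}, \cite{Co} show that
Frobenius exactness can fail. Benson, Etingof and Ostrik \cite{BEO}
conjectured that every category of moderate growth has a tensor functor
to their union $\Ver_{p^\infty}$. This conjecture would imply both of
our answers. As far as we know, for a general category of moderate
growth it has remained open whether $d$ is additive or multiplicative,
and whether its values are algebraic. We prove these consequences of the
conjecture directly; we do not prove the conjecture itself.

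One estimate in Section~4 follows Gichev's work \cite{Gi} on invariant function
algebras on compact groups. By passing to powers, he shows that an
endomorphism which is bounded in $L^2$ is a contraction in the uniform
norm \cite[Section~5]{Gi}. Thus estimates on isotypical components
produce points of the maximal ideal space. This space is a compact
semigroup whose invertible elements form the original group; for the
polynomials on $\rU(m)$ it is the matrix ball \cite[Section~2]{Gi}. We
attach to $X$ a multiplicative functional on the conjugation invariant
polynomials on $\rU(m)$ and estimate it on each irreducible character.
Gichev's argument then gives a point $g_X$ of the ball. This point is
invertible in the semigroup, hence unitary. Finally, we identify its
power $g_X^{p^r}$ by means of the Frobenius twist.

Several other tools are borrowed. The use of exterior powers to measure
objects, together with Lemma~\ref{alter}, is from
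\cite[Section~4]{CEO1}. The description of tilting modules by exterior
powers is due to Donkin \cite{Do}; see also \cite{CKM}, \cite{BEEO}.
Tensoring with large Steinberg modules goes back to Haboush \cite{Hab}
and is used in \cite{BEO}, \cite{Co}. Power operations defined by the
cyclic shift are classical; see \cite{Be}. Our derived Frobenius twist
plays a role similar to that of the Frobenius functor of \cite{Os}.

We now describe the contents. Section~1 fixes the notation and recalls
the facts that we need.

In Section~2, every polynomial representation of $\GL_m$ is evaluated on
$X$. The result is a graded object whose length is at most the dimension
of the representation.

In Section~3, this bound is used to show that $d$ is a dimension and
that $\ell(X^{\otimes n})$ differs from $d(X)^n$ by at most a polynomial
factor.

The matrix $g_X$ is constructed in Section~4, and its order is shown to
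be finite in Section~5. Examples are collected in Section~6.

Section~7 treats a finitely generated category. It contains an object
$Z$ and a Frobenius exact subcategory $\cD$ such that every simple
object occurs in $Z\otimes D$ for some $D\in\cD$.

\section{Preliminaries}

A {\it tensor category} is an essentially small $k$-linear abelian rigid
symmetric monoidal category with objects of finite length, finite
dimensional spaces of morphisms, and $\End(\one)=k$. A {\it tensor
functor} is $k$-linear, exact and symmetric monoidal; such a functor is
faithful. A {\it tensor subcategory} is full, contains $\one$, and is
closed under sums, tensor products, duals and subquotients. The tensor
product is biexact, a product of nonzero objects is nonzero, and
$\dim\End(X)\leq\ell(X)^2$; see \cite{EGNO}. Composition factors are
called {\it constituents}.

Throughout, $\cC$ is a tensor category of moderate growth. Since
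$\ell(X\otimes Y)\geq\ell(X)\ell(Y)$, the limit (\ref{defd}) exists and
\begin{equation}\label{fekete}
\ell(X^{\otimes n})\leq d(X)^n,\qquad d(X)\geq1\quad\text{if }X\neq0.
\end{equation}
Let $\cC^\bullet$ be the category of $\bbZ$-graded objects $Z=(Z^i)$ of
$\cC$ with finitely many nonzero components, whose symmetry follows the
Koszul sign rule. It is a tensor category of moderate growth, it
contains $\cC$ in degree $0$, and $d(Z)=d(\bigoplus_iZ^i)$.

Put $y_n=\sum_{\sigma\in S_n}\sgn(\sigma)\sigma\in kS_n$. Let $\La^nX$
be the image of $y_n$ in $X^{\otimes n}$, and set
\[
a(X)=\sup\{n:\ \La^nX\neq0\}.
\]
If $\La^nX=0$, then $\La^{n+1}X=0$, because $y_{n+1}\in y_nkS_{n+1}$.
For a vector space these are the usual exterior powers, and $a$ is the
dimension. We write $f^\la$ for the degree of the irreducible complex
character of $S_n$ indexed by a partition $\la$. The next lemma is known
\cite[Section~4]{CEO1}; a proof is included for convenience.

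\begin{lemma}\label{alter}
Let $X,Y\in\cC$. Then
\begin{itemize}
\item[\rm a)] $\La^n(X\oplus Y)\cong\bigoplus_{i+j=n}\La^iX\otimes
\La^jY$, and hence $a(X\oplus Y)=a(X)+a(Y)$;
\item[\rm b)] $a(Y)\leq a(X)$ if $Y$ is a subquotient of $X$;
\item[\rm c)] $\ell(X)\leq a(X)<\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $y_n\sigma=\pm y_n$, the image of $y_n$ in
$(X\oplus Y)^{\otimes n}$ is the direct sum of the images of
$X^{\otimes i}\otimes Y^{\otimes j}$. We have
$y_n=\sum\pm\sigma(y_i\otimes y_j)$, where $\sigma$ runs over the
shuffles, and different shuffles map
$X^{\otimes i}\otimes Y^{\otimes j}$ to different summands. This gives
a). In b), $Y^{\otimes n}$ is an equivariant subquotient of
$X^{\otimes n}$. For a composition series of $X$, we have
$(\mathrm{gr}\,X)^{\otimes n}=\mathrm{gr}(X^{\otimes n})$ equivariantly.
Hence $a(X)\geq a(\mathrm{gr}\,X)$, and the latter is at least $\ell(X)$
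by a).

Suppose that $a(X)=\infty$. Let $I_N\subseteq kS_N$ be the kernel of the
action on $X^{\otimes N}$ twisted by the sign. Then
$s=\sum_{\sigma\in S_N}\sigma\notin I_N$. Let $P=kS_Ne$, with $e$
idempotent, be the projective cover of the trivial module. Its socle is
$ks$, so the submodule $I_NP=I_Ne\subseteq I_N$ is zero.

Fix $n$ and a partition $\mu$ of $n$ with $f^\mu\geq(n!/2^n)^{1/2}$. Let
$q>n$ be a power of $p$, let $\la$ have $n$ parts equal to $q-1$, and
take $N=n(q-1)$. A Specht module $S^\la$ has a trivial submodule if each
$\la_i+1$ is divisible by a power of $p$ exceeding $\la_{i+1}$
\cite[Theorem~24.4]{Jam}, and this holds here. By Brauer reciprocity,
the ordinary character of $P$ contains the character indexed by $\la$.
Since $\mu\subseteq\la$, the branching rule shows that the projective
module $P|_{S_n}$ has an indecomposable summand of dimension at least
$f^\mu$. This summand is cyclic and is annihilated by $I_n\subseteq
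I_N$. Therefore
\[
\ell(X^{\otimes n})^2\geq\dim kS_n/I_n\geq(n!/2^n)^{1/2}
\]
for all $n$, which contradicts moderate growth.
\end{proof}

Let $V=k^m$, and let $\cP_m$ be the category of finite dimensional
polynomial representations of $\GL_m=\GL(V)$. Our reference for it is
\cite{Jan}. The character $\ch$ identifies its Grothendieck ring with
\[
R_m=\bbZ[t_1,\dots,t_m]^{S_m}=\bbZ[e_1,\dots,e_m],\qquad
e_i=\ch\La^iV.
\]
For a partition $\la$ of $n$ with at most $m$ parts, the Schur module
$\nabla(\la)$ has character $s_\la$ and simple socle $L(\la)$. By Weyl's
formula,
\begin{equation}\label{weyl}
\dim L(\la)\leq\dim\nabla(\la)\leq(n+1)^{m(m-1)/2}.
\end{equation}
The Frobenius twist $E^{(r)}$ of $E\in\cP_m$ has the same dimension as
$E$. Its character is $(\ch E)(t_1^q,\dots,t_m^q)$, where $q=p^r$.

For a composition $\alpha=(\alpha_1,\dots,\alpha_s)$ and an object $X$,
put $\La^\alpha X=\La^{\alpha_1}X\otimes\dots\otimes\La^{\alpha_s}X$.
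Let $\cT_m\subseteq\cP_m$ be the full subcategory of summands of finite
direct sums of the modules $\La^\alpha V$. A module is {\it tilting} if
it and its dual have good filtrations. The Steinberg module is
$\St_r=L((q-1)\rho)=\nabla((q-1)\rho)$, where $\rho=(m-1,\dots,1,0)$.

\begin{proposition}\label{tilt}
\begin{itemize}
\item[\rm a)] The objects of $\cT_m$ are exactly the polynomial tilting
modules. The natural functor $K^b(\cT_m)\to D^b(\cP_m)$ from the bounded
homotopy category to the bounded derived category is an equivalence, and
$\ch$ identifies the split Grothendieck ring of $\cT_m$ with $R_m$.
\item[\rm b)] We have $\St_r\in\cT_m$ and
\begin{equation}\label{stein}
\ch\St_r=\prod_{i<j}\frac{t_i^q-t_j^q}{t_i-t_j}.
\end{equation}
If $E\in\cP_m$, then $\St_r\otimes E\in\cT_m$ for all large $r$.
\end{itemize}
\end{proposition}

These facts are standard. Part a) combines \cite{Do} with the tilting
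theory of quasi-hereditary algebras \cite{Ri}, \cite[Ch.~III]{Hap},
applied to Schur algebras. For the last assertion of b), take $r$ so
large that $(q-1)\rho\pm\nu$ is dominant for every weight $\nu$ of $E$.
The tensor identity and Kempf's vanishing theorem give good filtrations
of $\St_r\otimes E$ and $\St_r\otimes E^*$, and $\St_r$ is self-dual up
to a power of the determinant \cite[II.3.18, II.4.5]{Jan}.

\section{Polynomial representations evaluated on an object}

For a composition $\alpha$ of $n$, let $y_\alpha\in kS_n$ be the
alternating sum over the corresponding Young subgroup. Its image in
$X^{\otimes n}$ is $\La^\alpha X$. Let $\cW$ be the category whose
objects are the compositions, with no nonzero morphisms between
compositions of different numbers, and with
\[
\Hom_\cW(\alpha,\beta)=y_\beta kS_n\cap kS_ny_\alpha
\]
for compositions of $n$. The composite of $c=y_\beta v:\alpha\to\beta$
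and $c':\beta\to\gamma$ is $c'v$. It does not depend on the choice of
$v$, since $c'\in kS_ny_\beta$. Concatenation of compositions and
permutation of blocks make $\cW$ a symmetric monoidal category.

An element $c\in\Hom_\cW(\alpha,\beta)$, acting on $X^{\otimes n}$,
vanishes on the kernel of $y_\alpha$ and takes values in the image of
$y_\beta$. Hence there is a unique morphism
$\bar c:\La^\alpha X\to\La^\beta X$ with $\bar c\,y_\alpha=c$. In the
notation above, $\bar c'\bar c\,y_\alpha=\bar c'y_\beta v=c'v$. Thus
\begin{equation}\label{webf}
\alpha\mapsto\La^\alpha X,\qquad c\mapsto\bar c
\end{equation}
is a $k$-linear symmetric monoidal functor $\cW\to\cC$.

After twisting by the sign, $\cW$ becomes the category of Young
permutation modules, also known as the Schur category or the polynomial
web category. It is generated by the morphisms $y_{i+j}$ between $(i,j)$
and $(i+j)$, in both directions. For $X=V$ they become the product and
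the coproduct of the exterior algebra. We use the following theorem; see
\cite[Section~3]{Do} and \cite[Section~4]{BEEO}.

\begin{proposition}\label{webs}
The functor $\cW\to\cP_m$, $\alpha\mapsto\La^\alpha V$, is full. Its
kernel is spanned by the morphisms which factor through a composition
having a part greater than $m$.
\end{proposition}

\begin{theorem}\label{funct}
Let $X\in\cC$ and $m=a(X)$. There are $k$-linear symmetric monoidal
functors $\Phi_X:\cT_m\to\cC$ and $H_X=(H^i_X):\cP_m\to\cC^\bullet$ such
that
\begin{itemize}
\item[\rm a)] $\Phi_X(\La^iV)=\La^iX$, and for $T\in\cT_m$ the object
$H_X(T)$ is $\Phi_X(T)$ placed in degree $0$;
\item[\rm b)] $H_X$ is the restriction of a cohomological functor on
$D^b(\cP_m)$; in particular, short exact sequences give long exact ones;
\item[\rm c)] $a(H_X(E))\leq\dim E$ for all $E\in\cP_m$.
\end{itemize}
\end{theorem}

\begin{proof}
The functor (\ref{webf}) annihilates every composition with a part
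greater than $m$. By Proposition~\ref{webs}, it descends to a symmetric
monoidal functor on the full subcategory formed by the modules
$\La^\alpha V$. Its extension to direct sums and summands is $\Phi_X$.
Define $H_X$ as the composite
\[
\cP_m\longrightarrow D^b(\cP_m)\simeq K^b(\cT_m)
\stackrel{\Phi_X}{\longrightarrow}K^b(\cC)
\longrightarrow\cC^\bullet,
\]
where the last arrow takes cohomology. The equivalence of
Proposition~\ref{tilt} is symmetric monoidal, hence so is its
quasi-inverse. The last arrow is symmetric monoidal by the K\"unneth
formula, since the tensor product of $\cC$ is biexact. Now a) and b)
hold by construction. If $N>\dim E$, then $y_N$ acts by zero on
$E^{\otimes N}$. Consequently it acts by zero on $H_X(E)^{\otimes N}$,
which proves c).
\end{proof}

\begin{corollary}\label{amult}
For all $X,Y\in\cC$, we have $a(X\otimes Y)\leq a(X)a(Y)$ and
$d(X)\leq a(X)$.
\end{corollary}

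\begin{proof}
Let $V,V'$ have dimensions $a(X),a(Y)$, and let $N>a(X)a(Y)$. Since
$\La^N(V\otimes V')=0$, the element
$\sum_\sigma\sgn(\sigma)\,\sigma\otimes\sigma$ vanishes in
\[
\End_{\GL(V)}(V^{\otimes N})\otimes\End_{\GL(V')}(V'^{\otimes N}).
\]
Applying $\Phi_X$ and $\Phi_Y$ to the two factors, we obtain
$\La^N(X\otimes Y)=0$. It follows that
$\ell(X^{\otimes n})\leq a(X^{\otimes n})\leq a(X)^n$.
\end{proof}

\begin{corollary}\label{small}
Let $m=a(X)$. Every constituent $L$ of $X^{\otimes n}$ satisfies
\[
a(L)\leq(n+1)^{m(m-1)/2}.
\]
\end{corollary}

\begin{proof}
We have $X^{\otimes n}=H^0_X(V^{\otimes n})$. By the long exact
sequences, $L$ occurs in $H^0_X(L(\la))$ for some constituent $L(\la)$
of $V^{\otimes n}$. Now use Lemma~\ref{alter},~b),
Theorem~\ref{funct},~c), and (\ref{weyl}).
\end{proof}

\section{The dimension}

\begin{theorem}\label{dimen}
The function $d$ extends to a ring homomorphism from the Grothendieck
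ring of $\cC$ to $\bbR$. If $m=a(X)$, then
\begin{equation}\label{growth}
(n+1)^{-m(m-1)/2}\,d(X)^n\leq\ell(X^{\otimes n})\leq d(X)^n
\end{equation}
for all $n\geq1$. Moreover, $d(F(X))=d(X)$ for every tensor functor $F$
defined on $\cC$.
\end{theorem}

\begin{proof}
Let $X,Y\neq0$ and $i,j\leq n$. Let $L$ and $L'$ be constituents of
$X^{\otimes i}$ and $Y^{\otimes j}$. By Corollaries~\ref{amult}
and~\ref{small}, $\ell(L\otimes L')\leq a(L)a(L')\leq(n+1)^c$, where $c$
depends only on $X$ and $Y$. Hence
\begin{equation}\label{twosi}
\ell(X^{\otimes i})\ell(Y^{\otimes j})
\leq\ell(X^{\otimes i}\otimes Y^{\otimes j})
\leq(n+1)^c\,\ell(X^{\otimes i})\ell(Y^{\otimes j}).
\end{equation}
Taking $i=j=n$ and extracting roots, we get $d(X\otimes Y)=d(X)d(Y)$.

For $0<\theta<1$ there is $\delta>0$ such that
$\ell(X^{\otimes i})\geq\delta(\theta d(X))^i$ for all $i$, and likewise
for $Y$. The binomial formula, (\ref{fekete}) and (\ref{twosi}) give
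\[
\delta^2\theta^n\big(d(X)+d(Y)\big)^n
\leq\ell\big((X\oplus Y)^{\otimes n}\big)
\leq(n+1)^c\big(d(X)+d(Y)\big)^n.
\]
Thus $d(X\oplus Y)=d(X)+d(Y)$. The numbers $\ell(Z^{\otimes n})$ depend
only on the class of $Z$ in the Grothendieck ring, so $d$ is additive on
exact sequences as well.

Consequently, $d(X)^n$ is the sum of $d(L)$ over the constituents $L$ of
$X^{\otimes n}$, counted with multiplicity. Since $d(L)\leq a(L)$,
Corollary~\ref{small} gives (\ref{growth}). For the same $L$ we have
$1\leq\ell(F(L))\leq a(F(L))\leq a(L)$. Hence the lengths of
$F(X)^{\otimes n}$ and $X^{\otimes n}$ differ by at most a polynomial
factor.
\end{proof}

For a finite category, $d$ is the Frobenius--Perron dimension, which is
the only character of the Grothendieck ring that is positive on simple
objects \cite[Section~3.3]{EGNO}. We use the same name in general.

\section{The unitary matrix of an object}

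Let $X\in\cC$ and $m=a(X)$. Define complex numbers $x_1,\dots,x_m$, up
to order, by
\begin{equation}\label{eigen}
\sum_{i=0}^md(\La^iX)\,t^i=\prod_{i=1}^m(1+x_it).
\end{equation}
We call them the {\it eigenvalues} of $X$, and put $x=(x_1,\dots,x_m)$
and $g_X=\diag(x_1,\dots,x_m)$. Thus $d(X)=x_1+\dots+x_m$. The zero
object has no eigenvalues. By Lemma~\ref{alter},~a), the list of
eigenvalues of a direct sum is the union of the lists of the summands.

For $Z\in\cC^\bullet$, set $\chi(Z)=\sum_i(-1)^id(Z^i)$. By
Theorem~\ref{dimen}, $\chi$ is additive and multiplicative.

\begin{proposition}\label{unitary}
For every $E\in\cP_m$,
\begin{equation}\label{euler}
\chi(H_X(E))=(\ch E)(x).
\end{equation}
The matrix $g_X$ is unitary and has determinant $1$.
\end{proposition}

\begin{proof}
By Theorem~\ref{funct}, the left side of (\ref{euler}) defines a ring
homomorphism $R_m\to\bbR$. It sends $e_i$ to $d(\La^iX)=e_i(x)$, which
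proves (\ref{euler}). Further, Corollary~\ref{amult} for $\cC^\bullet$
and Theorem~\ref{funct},~c) give
\begin{equation}\label{isoty}
|s_\la(x)|\leq d\big(H_X(\nabla(\la))\big)\leq\dim\nabla(\la).
\end{equation}

We now follow \cite[Section~5]{Gi}. Regard complex symmetric polynomials
as functions of the eigenvalues of a matrix in $\rU(m)$. The $s_\la$ are
orthonormal in $L^2(\rU(m))$, and at most $(n+1)^m$ of them have degree
at most $n$. By (\ref{isoty}), (\ref{weyl}) and the Cauchy--Schwarz
inequality, a symmetric polynomial $f$ of degree at most $n$ satisfies
\[
|f(x)|\leq(n+1)^{m^2/2}\,\|f\|_{L^2(\rU(m))}.
\]
Apply this to $f^N$, extract the $N$th root, and let $N\to\infty$. We
obtain
\[
|f(x)|\leq\sup_{\rU(m)}|f|.
\]
In particular, $|x_1^n+\dots+x_m^n|\leq m$ for all $n$. Hence the
rational function $\sum_i(1-x_it)^{-1}$ has no poles in the open unit
disc. Thus $|x_i|\leq1$ for all $i$, so that $g_X$ lies in the closed
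matrix ball. On the other hand, $\La^mX\neq0$, and therefore
$x_1\cdots x_m=d(\La^mX)\geq1$. This forces $|x_i|=1$ and
$x_1\cdots x_m=1$.
\end{proof}

Let $\Gamma\subset\bbC$ be the group of roots of unity whose order is a
power of $p$.

\begin{lemma}\label{regul}
Suppose that no ratio $x_i/x_j$ belongs to $\Gamma\setminus\{1\}$. Then
$H_X(E)$ is concentrated in degree $0$ for every $E\in\cP_m$, and
$x_1=\dots=x_m=1$.
\end{lemma}

\begin{proof}
We may assume $m\geq1$. By (\ref{stein}) and (\ref{euler}),
$d(\Phi_X(\St_r))\neq0$, so $\Phi_X(\St_r)\neq0$ for all $r$. For large
$r$, the object
\[
\Phi_X(\St_r)\otimes H_X(E)\cong H_X(\St_r\otimes E)
\]
is concentrated in degree $0$ by Proposition~\ref{tilt},~b). Hence so is
$H_X(E)$.

It follows from (\ref{euler}) that $s_\la(x)\geq0$ for all $\la$. For
the rectangular partition $(j^m)$ we have
$s_{(j^m)}(x)=(x_1\cdots x_m)^j=1$. Therefore
\[
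(x_1+\dots+x_m)^{mj}=\sum_{|\la|=mj}f^\la s_\la(x)\geq f^{(j^m)}
\geq\frac{(mj)!}{(j!)^m}\,(j+1)^{-m^2},
\]
where the last inequality comes from the hook formula. Letting
$j\to\infty$, we find that the positive number $x_1+\dots+x_m$ is at
least $m$. Since $|x_i|=1$, all $x_i$ equal $1$.
\end{proof}

\section{Roots of unity}

\begin{theorem}\label{main}
Let $x_1,\dots,x_m$ be the eigenvalues of $X\in\cC$. Choose $q=p^r$ so
that $(x_i/x_j)^q=1$ whenever $x_i/x_j\in\Gamma$. Then
\[
x_i^q=\pm1,\qquad i=1,\dots,m.
\]
Moreover, the object $Y=H_X(V^{(r)})$ of $\cC^\bullet$ satisfies
$a(Y)=m$, and all its eigenvalues equal $1$.
\end{theorem}

We shall compare $g_X^q$ with $g_Y$. The traces of their $n$th powers
can be compared directly only when $p$ does not divide $n$, and the
following lemma shows that this is enough.

\begin{lemma}\label{sums}
Let $u_1,\dots,u_m$ and $z_1,\dots,z_{m'}$ be nonzero complex numbers,
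where $m'\leq m$. Suppose that no ratio $u_i/u_j$ is a primitive $p$th
root of unity, and that $\sum_iu_i^n=\sum_jz_j^n$ for all $n\geq1$ prime
to $p$. Then the two lists coincide up to order.
\end{lemma}

\begin{proof}
Consider the signed measure $\nu=\sum_i\delta_{u_i}-\sum_j\delta_{z_j}$
and its rotation $\nu'$ by a $p$th root of unity. Their $n$th moments
agree for all $n\geq1$: this is clear if $p$ divides $n$, and otherwise
both vanish. By the Vandermonde determinant, $\nu'=\nu$. Thus $\nu$ is
constant on each coset of the group of $p$th roots of unity. Every such
coset contains a point different from all $u_i$, so $\nu\leq0$. Since
the total mass of $\nu$ is $m-m'\geq0$, we get $\nu=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The results obtained so far apply to the tensor category $\cC^\bullet$.
Write $Y=Y_+\oplus Y_-$, where $Y_+$ lives in even degrees and $Y_-$ in
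odd degrees. By Theorem~\ref{funct},~c),
\[
m'=a(Y)=a(Y_+)+a(Y_-)\leq\dim V^{(r)}=m.
\]
Let $z=(z_1,\dots,z_{m'})$ consist of the eigenvalues of $Y_+$ and the
negatives of the eigenvalues of $Y_-$. We have
$\chi(\La^jY_+)=d(\La^jY_+)$ and $\chi(\La^jY_-)=(-1)^jd(\La^jY_-)$.
Hence $\chi(\La^iY)=e_i(z)$ by Lemma~\ref{alter},~a). By
Proposition~\ref{tilt},~a), the map $T\mapsto\chi(\Phi_Y(T))$ defines a
ring homomorphism on $R_{m'}$. It follows that
\begin{equation}\label{chiy}
\chi(\Phi_Y(T))=(\ch T)(z)\quad\text{for all }T\in\cT_{m'}.
\end{equation}

Let $n$ be prime to $p$. Fix an isomorphism $\zeta\mapsto\hat\zeta$
between the groups of $n$th roots of unity in $k$ and in $\bbC$. For an
object $Z$ of any of our categories, let $Z_\zeta$ be the summand of
$Z^{\otimes n}$ on which the cyclic shift acts by $\zeta$. It is the
image of an idempotent of $kS_n$, so it is preserved by $k$-linear
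symmetric monoidal functors. With $V'=k^{m'}$, this gives
\begin{equation}\label{twoway}
H_X\big((V^{(r)})_\zeta\big)\cong Y_\zeta\cong\Phi_Y(V'_\zeta).
\end{equation}
For a polynomial representation $E$,
\begin{equation}\label{adams}
\sum_\zeta\hat\zeta\,\ch E_\zeta=(\ch E)(t_1^n,t_2^n,\dots).
\end{equation}
Indeed, the shift permutes the basis of $E^{\otimes n}$ obtained from a
weight basis of $E$. The contribution of an orbit of size $s>1$ contains
as a factor the sum of all $s$th roots of unity, so only the fixed
tensors remain. Combining (\ref{euler}), (\ref{chiy}), (\ref{twoway})
and (\ref{adams}), we obtain
\[
\sum_{i=1}^mx_i^{qn}=\sum_\zeta\hat\zeta\,\chi(Y_\zeta)
=\sum_{j=1}^{m'}z_j^n.
\]

If $x_i^q/x_j^q\in\Gamma$, then $x_i/x_j\in\Gamma$, and so $x_i^q=x_j^q$
by the choice of $q$. Thus Lemma~\ref{sums} applies to $u_i=x_i^q$. It
shows that $m'=m$ and that $z$ is the list $x_1^q,\dots,x_m^q$. In
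particular, no ratio of two eigenvalues of $Y_+$ lies in
$\Gamma\setminus\{1\}$, and the same holds for $Y_-$. By
Lemma~\ref{regul}, all eigenvalues of $Y_+$ and $Y_-$ equal $1$. Hence
$z_j=\pm1$ for all $j$.
\end{proof}

\begin{corollary}\label{cyclo}
For each $X\in\cC$ there is $r$ such that
$d(X)\in\bbZ[2\cos(\pi/p^r)]$. Every Galois conjugate of $d(X)$ has
absolute value at most $d(X)$.
\end{corollary}

\begin{proof}
The eigenvalues are powers of $\xi=e^{\pi i/q}$. Their list is invariant
under complex conjugation, because (\ref{eigen}) has real coefficients.
Hence $d(X)$ is a sum of numbers $\pm1$ and $\xi^j+\xi^{-j}$, all of
which lie in $\bbZ[\xi+\xi^{-1}]$.

Let $\gamma$ be an automorphism of $\overline\bbQ$. For any object $L$,
the number $\gamma(d(L))$ is a sum of $a(L)$ roots of unity. Summing
over the constituents of $X^{\otimes n}$ and using
Corollary~\ref{small}, we get
\[
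|\gamma(d(X))|^n\leq(n+1)^{m(m-1)/2}\,\ell(X^{\otimes n}).
\]
It remains to extract the $n$th root and pass to the limit.
\end{proof}

\begin{corollary}\label{gap}
If $1<d(X)<2$, then $d(X)=2\cos(\pi/p^s)$ for some $s$.
\end{corollary}

\begin{proof}
By Corollary~\ref{cyclo}, $d(X)$ is an algebraic integer whose
conjugates lie in $[-d(X),d(X)]\subset(-2,2)$. By Kronecker's theorem,
$d(X)=2\cos(2\pi/M)$ for some $M$. If $M$ were odd, the conjugate
$-2\cos(\pi/M)$ would have greater absolute value. Thus
$d(X)=2\cos(\pi/N)$ with $N>3$. The field generated by this number has
conductor $N$ for odd $N$ and $2N$ for even $N$. It is contained in
$\bbQ(e^{\pi i/p^r})$, whose conductor is a power of $p$. Hence $N$ is a
power of $p$.
\end{proof}

\section{Examples}

\begin{example}\rm
If $X$ is a representation of an affine group scheme, then
$d(\La^iX)=\binom mi$ with $m=\dim X$, and $g_X=1$. Now let $p>2$, and
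let $X$ be the odd line in the category of super vector spaces. The
element $y_n$ acts on $X^{\otimes n}$ by $n!$. Thus $a(X)=p-1$, and the
polynomial (\ref{eigen}) is $1+t+\dots+t^{p-1}$. The eigenvalues are the
negatives of the primitive $p$th roots of unity, and $x_i^p=-1$. Hence
both signs occur in Theorem~\ref{main}.
\end{example}

\begin{example}\label{verli}\rm
Let $p^r\geq3$, and let $X\in\Ver_{p^r}$ be the image of the standard
representation of $\mathrm{SL}_2$. Then $\La^2X=\one$, $\La^3X=0$, and
$d(X)=2\cos(\pi/p^r)$; see \cite{BEO}. Therefore
\[
g_X=\diag(e^{\pi i/p^r},e^{-\pi i/p^r}).
\]
Thus the union of the rings in Corollary~\ref{cyclo} cannot be replaced
by a smaller ring, and every value allowed by Corollary~\ref{gap} is
attained. The order of $g_X$ is not bounded in terms of $a(X)$.
\end{example}

\begin{example}\rm
Growth rates need not be multiplicative without the symmetry. Let $X$ be
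the fundamental representation of a free unitary quantum group over
$\bbC$. By Banica's fusion rules \cite{Ba}, all $X^{\otimes n}$ are
simple, whereas $(X\otimes X^*)^{\otimes n}$ has length $\binom{2n}n$.
Hence $d(X)=d(X^*)=1$ and $d(X\otimes X^*)=4$.
\end{example}

\section{Finitely generated categories}

We call $\cC$ {\it finitely generated} if it has an object $X$ such that
every object is a subquotient of a finite direct sum of tensor powers of
$X$. By \cite{CEO1}, a tensor category of moderate growth is Frobenius
exact if and only if it has a tensor functor to $\Ver_p$; the reader may
take this as the definition. We need one more theorem of Coulembier,
Etingof and Ostrik \cite{CEO2}: if $F$ is a tensor functor whose source
has a tensor functor to $\Ver_p$, then so does the category of all
subquotients of objects in the image of $F$.

\begin{theorem}\label{finit}
Let $\cC$ be finitely generated. There are an object $Z\in\cC$ and a
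Frobenius exact tensor subcategory $\cD\subseteq\cC$ such that every
simple object of $\cC$ is a constituent of $Z\otimes D$ for some simple
$D\in\cD$.
\end{theorem}

\begin{proof}
Let $X$ generate $\cC$, and let $m$, $q=p^r$ and $Y$ be as in
Theorem~\ref{main}. Let $\cD$ be the tensor subcategory generated by the
components $Y^i$.

By Lemma~\ref{regul} and Theorem~\ref{funct},~b), the functor
$H^0_Y:\cP_m\to\cC^\bullet$ is exact and symmetric monoidal. It takes
the determinant to $J=\La^mY$. Since $d(J\otimes J^*)=1$, the object
$J\otimes J^*$ is simple, so $J$ is invertible. Every rational
representation becomes polynomial after multiplication by a power of the
determinant. Hence $H^0_Y$ extends to a tensor functor on $\Rep\GL_m$.
Combining it with the shifts of degree, we get a tensor functor
\[
(\Rep\GL_m)^\bullet\longrightarrow\cC^\bullet.
\]
Its source has a tensor functor to super vector spaces (to vector spaces
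if $p=2$), and hence to $\Ver_p$. Each object of $\cD$, placed in degree
$0$, is a subquotient of an object in its image. By the theorem quoted
above, $\cD$ is Frobenius exact.

We claim that all constituents of $H^i_X(E^{(r)})$ belong to $\cD$, for
every $E\in\cP_m$ and every $i$. The action of $y_j$ on
$(V^{(r)})^{\otimes j}$ factors through $(\La^jV)^{(r)}$. Therefore
$\La^jY$ is a subquotient of $H_X((\La^jV)^{(r)})$. By
Theorem~\ref{main} and Theorem~\ref{funct},~c),
\[
d(\La^jY)=\binom mj\geq d\big(H_X((\La^jV)^{(r)})\big).
\]
Since $d$ is additive and positive, the two objects are isomorphic. This
proves the claim for the exterior powers of $V$, and hence for all
$E\in\cT_m$. Any $E\in\cP_m$ is isomorphic in $D^b(\cP_m)$ to a bounded
complex of such modules. The Frobenius twist is exact, so the claim
follows from Theorem~\ref{funct},~b).

Every partition with at most $m$ parts can be written as $\la=\mu+q\nu$,
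where $\mu,\nu$ are partitions and $\mu_i-\mu_{i+1}<q$ for
$i=1,\dots,m$, with $\mu_{m+1}=0$. There are finitely many such $\mu$.
Let $Z$ be the direct sum of all $H^i_X(L(\mu))$. By Steinberg's tensor
product theorem \cite[II.3.17]{Jan},
$L(\la)\cong L(\mu)\otimes L(\nu)^{(r)}$. Hence
\[
H^0_X(L(\la))\cong\bigoplus_iH^i_X(L(\mu))\otimes
H^{-i}_X\big(L(\nu)^{(r)}\big).
\]
As in the proof of Corollary~\ref{small}, each simple object of $\cC$
occurs in some $H^0_X(L(\la))$. The theorem now follows from the claim.
\end{proof}

\begin{corollary}
If a finitely generated tensor category of moderate growth has
infinitely many simple objects, then so does one of its Frobenius exact
tensor subcategories.\qed
\end{corollary}

\end{document}
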